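\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jj}{\mathbf{j}}
\renewcommand{\O}{\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{On the $\Gamma$-limit of singular perturbation problems for scalar
conservation laws: entropy production without jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
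\maketitle

\begin{abstract}
Bounded limits of sequences with bounded energy
\[
I_\e(h,\psi)=\int_\O\e|\nabla\psi|^2+\frac1\e|h-A(\psi)|^2\,dx,
\qquad \Div h=0,\qquad \O\subset\R^N,
\]
are weak solutions of $\Div A(u)=0$ with finite entropy production. The
concentration conjecture, which goes back to De Lellis, Otto and
Westdickenberg, asserts that the entropy production of such a solution is
carried by its jump set. We show that it is false for every genuinely
nonlinear flux of class $C^3$, in every dimension $N\geq3$. For instance, the
Burgers equation in two space variables has a solution with finite entropy
production which, inside a ball, is continuous outside an $\HH^2$-null set and
dissipates exactly as much as a planar shock. The part of its entropy
production that has the wrong sign is nonzero, but can be made arbitrarily
small. At this solution the $\Gamma$-limit of $I_\e$ exists and is positive.
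It is therefore not an interfacial energy, although on $BV$ it is the
interfacial energy of one-dimensional profiles.
\end{abstract}

\section{Introduction}

\begin{definition}
Let $I_\e$, $\e>0$, be functionals on a metric space with values in
$[0,+\infty]$. Their lower and upper $\Gamma$-limits at a point $\phi$ are
\begin{align*}
(\Gamma\text{-}\liminf I_\e)(\phi)&:=\inf\Big\{\liminf_{\e\to0^+}I_\e(\phi_\e):\
\phi_\e\to\phi\Big\},\\
(\Gamma\text{-}\limsup I_\e)(\phi)&:=\inf\Big\{\limsup_{\e\to0^+}I_\e(\phi_\e):\
\phi_\e\to\phi\Big\}.
\end{align*}
When the two agree, we write $(\Gamma\text{-}\lim I_\e)(\phi)$.
\end{definition}

Poliakovsky \cite{P1,P2} studied the $\Gamma$-limits of functionals
\begin{equation}\label{general}
\int_\O\frac1\e F\big(\e^n\nabla^n\phi,\ldots,\e\nabla\phi,\phi\big)\,dx,
\qquad\phi=(\nabla w,h,\psi),\quad\Div h=0.
\end{equation}
He associated with them three energies $K^*\leq K_{per}\leq K_1$. Each is the
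integral over the jump set of a cell energy, computed with arbitrary, periodic
and one-dimensional profiles respectively. For limits in $BV\cap L^\infty$ he
proved that $K^*$ is a lower bound \cite{P2} and that $K_{per}$ is an upper
bound \cite{P1}. However, limits of finite energy need not belong to $BV$, as
the Aviles--Giga functional shows \cite{ADM}. To complete such a theory one has
to know whether their energy is nevertheless carried by the jump set.

This question has a classical form for the following member of the family
\eqref{general}. Given a flux $A\in C^3(\R,\R^N)$, set
\begin{equation}\label{energy}
I_\e(h,\psi):=\int_\O\e|\nabla\psi|^2+\frac1\e|h-A(\psi)|^2\,dx
\end{equation}
for $\psi\in H^1(\O)$ and $h\in L^2(\O,\R^N)$ with $\Div h=0$, and
$I_\e:=+\infty$ otherwise. All $\Gamma$-limits are taken in $L^1$. For $N=2$
and $A(v)=(\cos v,\sin v)$ this is the local form of the micromagnetic energy
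of Rivi\`ere and Serfaty \cite{RS}. Its evolutionary version is related to
large deviations for conservation laws \cite{BBMN}. A limit of finite energy
has the form $(A(u),u)$, where
\begin{equation}\label{law}
\Div A(u)=0 .
\end{equation}
Here time, if present, is one of the $N$ variables.

\begin{definition}
The flux $A$ is \emph{genuinely nonlinear} if there is no $\xi\neq0$ such that
$\xi\cdot A'$ vanishes on an interval. For a bounded weak solution $u$ of
\eqref{law} in $\O$, define a distribution on $\O\times\R$ by
\[
\sigma_u(x,v):=\Div_xA\big(\min\{u(x),v\}\big).
\]
We say that $u$ has \emph{finite entropy production} if $\sigma_u$ is a locally
finite measure. For an entropy $\eta\in C^2(\R)$, with entropy flux $q$ given
by $q'=\eta'A'$, the \emph{entropy production} is then the measure
\begin{equation}\label{production}
\mu_\eta(u):=\Div q(u)=-\int_\R\eta''(v)\,\sigma_u(\cdot,dv).
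\end{equation}
\end{definition}

This is the kinetic formulation of \cite{LPT}. Kruzhkov's entropy solutions are
those with $\sigma_u\geq0$. Every bounded limit of finite energy has finite
entropy production (Proposition \ref{lower}), but $\sigma_u$ may change sign.

De Lellis, Otto and Westdickenberg \cite{DOW} proved that, for a genuinely
nonlinear flux, solutions with finite entropy production share much of the
structure of $BV$ functions. There is an $\HH^{N-1}$-rectifiable set $J$ on
which $u$ has one-sided traces, and outside $J$ the mean oscillation of $u$
vanishes. The following statement would complete their theorem; see
\cite{DOW,COW,M1}.

\medskip
\noindent\textbf{Concentration conjecture.} \emph{If $A$ is genuinely nonlinear
and $u$ has finite entropy production, then every measure $\mu_\eta(u)$ is
concentrated on the rectifiable set $J$.}
\medskip

The earlier results known to us are all positive.
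\begin{itemize}
\item For $u\in BV$ the conjecture follows from the chain rule.
\item For $N=2$ it was proved for entropy solutions by De Lellis and Rivi\`ere
\cite{DR} and by Bianchini and Marconi \cite{BM}. Without a sign condition,
Marconi proved it for the Burgers equation \cite{M1} and for the
Rivi\`ere--Serfaty model \cite{M2}. Dafermos \cite{Daf} had shown that
continuous weak solutions in one space variable produce no entropy.
\item For $N\geq3$, continuous entropy solutions do not dissipate
\cite{BBM,Sil}, and entropy solutions are continuous outside the jump set
\cite{Sil}. Marconi \cite{M3} estimated the dimension of the set of
non-Lebesgue points without a sign condition.
\end{itemize}
For the parallel question about the planar eikonal equation we refer to
\cite{DO,LM,LLP}.

Our main result is that the conjecture fails as soon as there are two space
variables, whatever the flux.

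\begin{theorem}\label{main}
Let $N\geq3$ and let $A\in C^3(\R,\R^N)$ be genuinely nonlinear. There are a
bounded weak solution $u$ of \eqref{law} in $\R^N$ with finite entropy
production, and a bounded open set $U$, with the following properties.
\begin{itemize}
\item[(i)] $u$ is continuous at $\HH^{N-1}$-a.e.\ point of $U$.
\item[(ii)] $\mu_\eta(u)(U)<0$ for every entropy with $\eta''>0$.
\item[(iii)] Every $\mu_\eta(u)$ vanishes on all Borel subsets of $U$ of
$\sigma$-finite $\HH^{N-1}$ measure.
\end{itemize}
\end{theorem}

Theorem \ref{main} follows from a more precise result in dimension three. Let
$N=3$ and let $I$ be a bounded open interval such that
\begin{equation}\label{H}
\det\big(A'(s_1),A''(s_2),A'''(s_3)\big)\neq0
\qquad\text{for all }s_1,s_2,s_3\in\bar I.
\end{equation}
A \emph{polyhedral solution} is a weak solution of \eqref{law} in $\R^3$ which
is constant on each component of the complement of finitely many planes.

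\begin{theorem}\label{precise}
Assume \eqref{H}. Let $u_0$ be a polyhedral solution with values in $I$, let
$\O\subset\R^3$ be an open ball and let $\tau>0$. There is a weak solution
$u:\R^3\to\bar I$ with finite entropy production such that
\begin{itemize}
\item[(i)] $u=u_0$ outside $\O$, and $\LL^3(\{u\neq u_0\})\leq\tau$;
\item[(ii)] $u$ is continuous at $\HH^2$-a.e.\ point of $\O$;
\item[(iii)] $\mu_\eta(u)(\O)=\mu_\eta(u_0)(\O)$ for every entropy $\eta$;
\item[(iv)] $\big|\,|\sigma_u|(\O\times\R)-|\sigma_{u_0}|(\O\times\R)\big|\leq\tau$.
If $\sigma_{u_0}\geq0$, then moreover $\sigma_u^-(\O\times\R)\leq\tau$.
\end{itemize}
\end{theorem}

For example, \eqref{H} holds on every interval for the Burgers equation
\[
\partial_tu+\partial_x\frac{u^2}2+\partial_y\frac{u^3}3=0,
\]
and we may take for $u_0$ the standing shock $-\operatorname{sgn}x$. The shock
can thus be removed from a ball of space-time. Nothing changes outside the
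ball, and the total dissipation inside it stays the same.

\begin{theorem}\label{gamma}
The solution $u$ of Theorem \ref{precise} can be chosen so that
\[
(\Gamma\text{-}\lim I_\e)\big(A(u),u\big)=2\,|\sigma_u|(\O\times\R).
\]
If $u_0$ has a jump in $\O$ and $\tau$ is small, this number is positive, while
every integral over the jump set of $u$ in $\O$ vanishes. In particular none of
$K^*$, $K_{per}$, $K_1$ represents the $\Gamma$-limit on the whole set where it
is finite.
\end{theorem}

On $BV$ the three energies all equal $2|\sigma_u|(\O\times\R)$ for the
functional \eqref{energy}; see Remark \ref{onBV}. The failure is therefore not
due to a wrong cell energy.

The mechanism is the following. In $\R^3$, the Rankine--Hugoniot condition for
a jump from $a$ to $c$ leaves a circle of admissible normals. For each
$b\in(a,c)$ there is a direction along which the jump splits into two parallel
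jumps, from $a$ to $b$ and from $b$ to $c$. We fold a given shock into a zigzag
whose two families of faces split near $a$ and near $c$. This multiplies the
size of the jumps by at most $1-\delta$, and the mass of $\sigma_u$ by at most
$1+C\delta^3$. After $n$ steps, with $n\delta$ large and $n\delta^3$ small, the
jumps are small and the mass is almost unchanged.

Folding and splitting displace some flux, which has to be returned exactly and
at negligible cost. We return it through closed polyhedral tubes that cross the
shock. The two operations then appear as the convexity and the subadditivity of
a relaxed cell energy. These are the counterparts of the conditions of Ambrosio
and Braides \cite{AB} for partitions, where there is no flux to return.
Replacing a wall by a microstructure is an idea familiar from \cite{ADM}, and
the final iteration is of the kind used in convex integration.

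\begin{remark}
We treat the conjecture in the class of \cite{DOW,M1}, where the entropy
production has no prescribed sign. This is the class relevant to
$\Gamma$-convergence. In our examples the negative part of $\sigma_u$ is small
but not zero, and we do not decide the question for Kruzhkov solutions. Nor do
we claim that $u$ is continuous everywhere. Notation and the results quoted
from the literature are collected in the Appendix.
\end{remark}

\section{The kinetic lower bound}

The argument in this section is standard; compare \cite{RS,BBMN}.

\begin{proposition}\label{lower}
For every bounded weak solution $u$ of \eqref{law} in a bounded open set $\O$,
\[
(\Gamma\text{-}\liminf I_\e)\big(A(u),u\big)\geq2\,|\sigma_u|(\O\times\R),
\]
where the right-hand side is $+\infty$ if $\sigma_u$ is not a finite measure.
\end{proposition}

\begin{proof}
Let $\zeta\in C_c^\infty(\O\times\R)$ with $|\zeta|\leq1$, and let $(h,\psi)$
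have finite energy. Test $\Div h=0$ with $\int_{-\infty}^{\psi}\zeta(x,v)\,dv$,
and use that the divergence of $\int_{-\infty}^\psi\zeta(x,v)A(v)\,dv$ has
integral zero. This gives
\[
\int_\O\zeta(x,\psi)\big(h-A(\psi)\big)\cdot\nabla\psi\,dx
=-\int_\O\int_{-\infty}^{\psi}\big(h-A(v)\big)\cdot\nabla_x\zeta(x,v)\,dv\,dx .
\]
The left-hand side is at most $\frac12I_\e(h,\psi)$ in absolute value. As
$(h,\psi)\to(A(u),u)$ in $L^1$, the right-hand side tends to
\[
-\int_{\O\times\R}\big(A(u)-A(\min\{u,v\})\big)\cdot\nabla_x\zeta\,dx\,dv
=-\langle\sigma_u,\zeta\rangle .
\]
Take the supremum over $\zeta$.
\end{proof}

From now on $N=3$, until the proof of Theorem \ref{main}.

\begin{definition}
A \emph{jump} is a triple $\jj=(a,c,\nu)$ with $a\neq c$, $|\nu|=1$ and
$\nu\cdot(A(c)-A(a))=0$. We identify it with $(c,a,-\nu)$, so that we may
assume $a<c$. The \emph{elementary solution} $u^{\jj}$ equals $a$ on
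$\{x\cdot\nu<0\}$ and $c$ on $\{x\cdot\nu>0\}$. We set
\[
P_\nu(v):=\nu\cdot\big(A(v)-A(a)\big),\qquad
m(a,c,\nu):=\int_a^c|P_\nu(v)|\,dv .
\]
\end{definition}

The planes defining a polyhedral solution $u$ cut each other into finitely many
relatively open convex polygons, possibly unbounded. Those across which $u$
changes its value are the \emph{facets} of $u$. Each facet carries a jump. On a
facet with jump $(a,c,\nu)$, $a<c$, the measure $\sigma_u$ has density
$P_\nu(v)\mathbf 1_{(a,c)}(v)$ with respect to $\HH^2\otimes dv$. Hence, for
open $U$,
\begin{equation}\label{mass}
M(u,U):=|\sigma_u|(U\times\R)=\int_{J_u\cap U}m(u^-,u^+,\nu_u)\,d\HH^2 .
\end{equation}

\begin{proposition}\label{upper}
If $u$ is a polyhedral solution and $\O$ is a ball, then
\[
(\Gamma\text{-}\lim I_\e)\big(A(u),u\big)=2M(u,\O).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{lower} only the upper bound is needed. We use Theorem
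\ref{polupper}. Let $\chi\in C_c^\infty(\R^3)$ equal $1$ near $\bar\O$, and put
$\Psi(x):=\int_0^1sA(u(sx))\times x\,ds$. The field $\Psi$ is locally bounded
and locally of bounded variation, and $\curl\Psi=A(u)$. So the pair
$(\curl(\chi\Psi),\chi u)$ satisfies the hypotheses of that theorem, and it
equals $(A(u),u)$ near $\bar\O$.

It remains to show that the one-dimensional cell energy of a jump $(a,c,\nu)$
is at most $2m(a,c,\nu)$. Given $\gamma>0$, let $\phi$ go from $a$ to $c$ in
finite time according to $\phi'=|P_\nu(\phi)|+\gamma$, and extend it by
constants. Set $\psi:=\phi(x\cdot\nu)$ and $h:=A(\psi)-P_\nu(\psi)\nu$. Then
$h\cdot\nu$ is constant, so $\Div h=0$. The energy of this profile is
\[
\int_\R\phi'^2+P_\nu(\phi)^2\leq2\int_\R\phi'^2=2m(a,c,\nu)+2\gamma(c-a).
\]
Mollify $\phi$ slightly and let $\gamma\to0$.
\end{proof}

\begin{remark}\label{onBV}
By the chain rule, \eqref{mass} holds for every bounded $BV$ solution.
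Proposition \ref{lower} on a cube bounds the three cell energies from below by
$2m$, and the proof above bounds them from above by $2m$. Hence
$K^*=K_{per}=K_1=2|\sigma_u|(\O\times\R)$ on $BV$.
\end{remark}

\section{The cell formula for polyhedral solutions}\label{cell}

In this section and the next we assume \eqref{H}, and all solutions take their
values in $I$. We first record the geometry of the curve $A(I)$.

\begin{lemma}\label{curve}
There is a continuous function $D$ on $\bar I^4$, without zeros, such that
\begin{equation}\label{vander}
\det\big(A(s_1)-A(s_0),A(s_2)-A(s_0),A(s_3)-A(s_0)\big)
=D(s_0,\ldots,s_3)\prod_{i<j}(s_j-s_i).
\end{equation}
In particular no four points of the curve are coplanar. Moreover:
\begin{itemize}
\item[(a)] For each $s\in I$ there is $\xi_s\in\R^3$ with
$\xi_s\cdot(A(v)-A(s))>0$ for all $v\in I\setminus\{s\}$.
\item[(b)] Let $v_1<a<v_2<c<v_3$ belong to $I$. For $s\in\{a,c\}$, let $C_s$ be
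the open cone of combinations, with positive coefficients, of the three
independent vectors $A(v_i)-A(s)$. Then $A(c)-A(a)\in C_a$ and
$A(a)-A(c)\in C_c$.
\end{itemize}
\end{lemma}

\begin{proof}
Newton's interpolation formula gives \eqref{vander} with
\[
D=\det\big(A[s_0,s_1],A[s_0,s_1,s_2],A[s_0,s_1,s_2,s_3]\big).
\]
A divided difference of order $k$ is an average of $A^{(k)}/k!$. By
multilinearity, $12D$ is an average of the determinants \eqref{H}, and these
have constant sign.

For (a), let $\beta$ be the right endpoint of $I$. Take $s_0=s$, $s_2=\beta$,
$s_3=v$ in \eqref{vander}, divide by $s_1-s$ and let $s_1\to s$. We obtain
\[
\det\big(A'(s),A(\beta)-A(s),A(v)-A(s)\big)
=D(s,s,\beta,v)\,(\beta-s)^2(v-s)^2(v-\beta),
\]
which has constant sign for $v\in I\setminus\{s\}$.

For (b), Cramer's rule and \eqref{vander} show that the coefficients of the
affine relation among five ordered points of the curve alternate in sign. Thus
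there are positive numbers $\lambda_1,\lambda_2,\lambda_3,\lambda_a,\lambda_c$
with
\[
\sum_i\lambda_iA(v_i)=\lambda_aA(a)+\lambda_cA(c),\qquad
\sum_i\lambda_i=\lambda_a+\lambda_c .
\]
Subtract $(\lambda_a+\lambda_c)A(s)$ from both sides of the first identity.
\end{proof}

\begin{definition}
Let $g$ be a bounded nonnegative function on the set of jumps with states in
$I$. For a polyhedral solution $u$ and a bounded open set $U$, put
\[
G(u,U):=\int_{J_u\cap U}g(u^-,u^+,\nu_u)\,d\HH^2 .
\]
A \emph{competitor} for $\jj=(a,c,\nu)$ is a pair $(w,Q)$ with the following
properties. The set $Q$ is an open cube centred at the origin, with two faces
orthogonal to $\nu$. The function $w$ is a polyhedral solution which equals
$u^{\jj}$ outside a compact subset of $Q$. If $R$ is the side of $Q$, the
\emph{cell energy} of the competitor is $G(w,Q)/R^2$.

We denote by $\bar g(\jj)$ the infimum of the cell energies of all competitors
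for $\jj$, and by $\bar G$ the functional with density $\bar g$. We extend
$\bar g$ and $m$ to normals of any length by positive homogeneity.
\end{definition}

Clearly $0\leq\bar g\leq g$.

\begin{lemma}\label{insert}
Let $u$ be a polyhedral solution, $U$ a bounded open set and $\tau,r>0$. For
each of the finitely many jumps $\jj$ of $u$, fix a competitor, with cell
energy $e(\jj)$. Then there is a polyhedral solution $\tilde u$ with
\[
G(\tilde u,U)\leq\int_{J_u\cap U}e(u^-,u^+,\nu_u)\,d\HH^2+\tau ,
\]
which differs from $u$ only in finitely many disjoint cubes. These cubes are
compactly contained in $U$, have diameter less than $r$, and have total volume
less than $\tau$. In each of them, $u$ is a translate of some $u^{\jj}$, and
$\tilde u$ is a rescaled translate of the competitor for $\jj$.

Consequently, every competitor $(w,Q)$ for $\jj$ satisfies
\begin{equation}\label{twice}
R^2\,\bar g(\jj)\leq\bar G(w,Q).
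\end{equation}
\end{lemma}

\begin{proof}
In the plane of each facet take a square grid of mesh $\rho$, aligned with the
cube of the corresponding competitor. Keep the squares of the facet which lie
in $U$ at distance more than $\sqrt\rho$ from $\partial U$ and from the other
planes defining $u$. For small $\rho$, the open cubes having these squares as
middle sections are disjoint, and $u$ is a translate of an elementary solution
in each. Replace $u$ there by the rescaled competitor. The result is a
polyhedral solution, since nothing changes near the boundaries of the cubes.
As $\rho\to0$, both the uncovered area of $J_u\cap U$ and the volume of the
cubes tend to zero. This proves the first assertion.

Applied to $w$ in $Q$, with almost optimal competitors, the construction gives
new competitors for $\jj$. This proves \eqref{twice}.
\end{proof}

We now build competitors from tubes. In a region where the solution equals $s$,
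we may replace $s$ by another state $v$ inside any cylinder parallel to
$A(v)-A(s)$. The next definition describes how such cylinders are joined.

\begin{definition}
For $d\neq0$, let $\pi_d$ be the orthogonal projection onto $d^\perp$. A
\emph{section} for $d$ is a nondegenerate triangle or parallelogram
$\Sigma\subset d^\perp$ with a vertex at the origin. Its \emph{type} is
``triangle'' or ``parallelogram'', and its \emph{flux} is $|d|\,\HH^2(\Sigma)$.

A \emph{joint} from $d$ to $d'$ is a plane $Z=n^\perp$ with $|n|=1$ and
$n\cdot d=n\cdot d'>0$. It \emph{carries} a section $\Sigma$ for $d$ to the
section $\pi_{d'}(Z\cap\pi_d^{-1}\Sigma)$ for $d'$.
\end{definition}

A joint exists whenever $d$ and $d'$ are independent. It preserves the type. It
also preserves the flux, which on both sides equals
$(n\cdot d)\,\HH^2(Z\cap\pi_d^{-1}\Sigma)$.

\begin{lemma}\label{six}
Let $d_1,d_2,d_3$ be linearly independent, and let $\Sigma,\Sigma'$ be sections
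for $d_1$ with the same type and flux. Then there are six joints along the
sequence $d_1,d_2,d_3,d_1,d_2,d_3,d_1$ whose composition carries $\Sigma$ to
$\Sigma'$.
\end{lemma}

\begin{proof}
Read indices modulo $3$, and write points as $x_1d_1+x_2d_2+x_3d_3$. Use
$(x_{i+1},x_{i+2})$ as coordinates of the projection onto $d_i^\perp$. For
every $\lambda\in\R$, the plane $\{x_i+x_{i+1}+\lambda x_{i+2}=0\}$ is a joint
from $d_i$ to $d_{i+1}$. In these coordinates it acts by the matrix
$T_\lambda$, where
\[
T_\lambda=\begin{pmatrix}0&1\\-1&-\lambda\end{pmatrix},\qquad
T_{\lambda'}T_\lambda=-\begin{pmatrix}1&0\\-\lambda'&1\end{pmatrix}
\begin{pmatrix}1&\lambda\\0&1\end{pmatrix}.
\]
Every matrix of $SL_2(\R)$ is a product $L_1U_1L_2U_2$ of lower and upper
unipotent matrices. Indeed, $L_1U_1L_2$ can be any such matrix with nonzero
upper right entry, and a right factor $U_2$ reduces the general case to this
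one. Since $T_0^2=-\mathrm{Id}$, every matrix of $SL_2(\R)$ is a product of six
matrices $T_\lambda$. Finally, two sections with the same type and area are
related by an element of $SL_2(\R)$.
\end{proof}

Until the end of this section, fix a jump $\jj=(a,c,\nu)$ with $a<c$, and put
\[
d:=A(c)-A(a),\quad\Pi:=\nu^\perp,\quad
H_a:=\{x\cdot\nu<0\},\quad H_c:=\{x\cdot\nu>0\}.
\]
Fix also $v_1,v_2,v_3$ as in Lemma \ref{curve}(b). A positive combination of
the numbers $P_\nu(v_i)$ equals $\nu\cdot d=0$. At most one of them vanishes,
because no four points of the curve are coplanar. So we can rename the three
states $v_+,v_\circ,v_-$ in such a way that $P_\nu(v_+)>0>P_\nu(v_-)$. Note
that
\begin{equation}\label{same}
\nu\cdot\big(A(v)-A(a)\big)=\nu\cdot\big(A(v)-A(c)\big)=P_\nu(v).
\end{equation}

\begin{definition}
A \emph{path} is a polygonal line with edges $\Gamma_j=[X_{j-1},X_j]$, together
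with the following data.
\begin{itemize}
\item Each edge has a \emph{background} $s_j\in\{a,c\}$ and a \emph{state}
$w_j\in I\setminus\{s_j\}$. It lies in $\bar H_{s_j}$, and $X_j-X_{j-1}$ is a
positive multiple of $d_j:=A(w_j)-A(s_j)$.
\item Each edge has a section $\Sigma_j$ for $d_j$. Between consecutive edges
there is a joint $Z_j$ from $d_j$ to $d_{j+1}$ which carries $\Sigma_j$ to
$\Sigma_{j+1}$.
\end{itemize}
An edge is \emph{flat} if it lies in $\Pi$. A \emph{circuit} is a simple closed
path such that
\begin{itemize}
\item the section of each flat edge lies in $\bar H_{s_j}$ and has a side in
$\Pi$;
\item each vertex $X_j\in\Pi$ is either an endpoint of a flat edge, with
$s_j=s_{j+1}$, or a \emph{crossing}, which means that $s_j\neq s_{j+1}$ and
$Z_j=\Pi$.
\end{itemize}
\end{definition}

For a flat edge, let $\ell_j$ be the length of the side of $\Sigma_j$ in $\Pi$.
Each side of $\Sigma_j$ defines a jump, between the state $w_j$ inside the
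cylinder $\pi_{d_j}^{-1}\Sigma_j$ and the value of $u^{\jj}$ just outside it.
Let $e_j$ be the sum, over the sides, of the length of the side times the value
of $\bar g$ at this jump. A side with equal states contributes zero.

\begin{lemma}\label{tube}
For every circuit,
\[
\bar g(\jj)\sum_{\Gamma_j\ \mathrm{flat}}|\Gamma_j|\,\ell_j\leq
\sum_{\Gamma_j\ \mathrm{flat}}|\Gamma_j|\,e_j
+\|g\|_\infty\sum_{\Gamma_j\ \mathrm{not\ flat}}|\Gamma_j|\per(\Sigma_j).
\]
\end{lemma}

\begin{proof}
For $\rho>0$ let
\[
B_j:=X_j+\rho\,\big(Z_j\cap\pi_{d_j}^{-1}\Sigma_j\big),
\]
and let $V_j$ be the convex hull of $B_{j-1}\cup B_j$. For small $\rho$, the
set $V_j$ is a truncated prism with bases $B_{j-1}$ and $B_j$, and its lateral
faces are parallel to $d_j$. Two consecutive prisms lie on opposite sides of
the plane of their common base. The other pairs are disjoint, since the polygon
is simple.

Moreover $V_j\subset\bar H_{s_j}$, because this holds for both bases. Indeed,
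at a vertex off $\Pi$ it holds for small $\rho$. At a crossing the base lies in
$\Pi$. At an endpoint of a flat edge it follows from the condition on the
section.

Define $w:=w_j$ on $V_j$ and $w:=u^{\jj}$ elsewhere. Then
\[
A(w)-A(u^{\jj})=\sum_jd_j\mathbf 1_{V_j}.
\]
This field is tangent to the lateral faces. Its normal component is continuous
across each $B_j$, by the definition of a joint. Hence it is divergence free,
and $(w,Q)$ is a competitor for $\jj$ if the cube $Q$ is large enough.

The lateral face of $V_j$ over a side of $\Sigma_j$ of length $\ell$ has area
$\rho\ell|\Gamma_j|+O(\rho^2)$. The bases have area $O(\rho^2)$. Outside the
prisms, $w$ has only the jump $\jj$, on $\Pi$. Therefore
\begin{multline*}
\bar G(w,Q)\leq\bar g(\jj)\Big(R^2-\rho\sum_{\mathrm{flat}}|\Gamma_j|\ell_j\Big)
+\rho\sum_{\mathrm{flat}}|\Gamma_j|e_j\\
+\rho\|g\|_\infty\sum_{\mathrm{not\ flat}}|\Gamma_j|\per(\Sigma_j)+O(\rho^2).
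\end{multline*}
Use \eqref{twice}, divide by $\rho$ and let $\rho\to0$.
\end{proof}

The next lemma provides the part of a circuit that returns the flux. Its point
is that the cost depends on the flux only, and not on the shapes of the end
sections.

\begin{lemma}\label{excursion}
Let $s\in\{a,c\}$ and $z\in C_s\cap\Pi$. Put
$(w',w'',w'''):=(v_-,v_\circ,v_+)$ if $s=a$, and
$(w',w'',w'''):=(v_+,v_\circ,v_-)$ if $s=c$. There is a constant $C(z)$ with
the following property.

Let $\Sigma'$ and $\Sigma'''$ be sections for $A(w')-A(s)$ and $A(w''')-A(s)$,
with the same type and the same flux $\Phi$. Then there is a path from $0$ to
$z$, with background $s$, which lies in $H_s$ except for its endpoints. Its
first edge has state $w'$ and section $\Sigma'$, its last edge has state $w'''$
and section $\Sigma'''$, and
\begin{equation}\label{cheap}
\sum_j|\Gamma_j|\per(\Sigma_j)\leq C(z)\sqrt\Phi .
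\end{equation}
\end{lemma}

We call any translate of this path by a vector of $\Pi$ an
\emph{$s$-excursion} with displacement $z$.

\begin{proof}
Write $z=z_1+z_2+z_3$, where $z_1,z_2,z_3$ are positive multiples of
$A(w')-A(s)$, $A(w'')-A(s)$, $A(w''')-A(s)$. Let $h_i$ be the component of
$z_i$ along the unit normal pointing into $H_s$. By \eqref{same} we have
$h_1>0$ and $h_1+h_2=-h_3>0$. For $0<\gamma<1/4$, consider the polygonal line
whose fifteen consecutive edge vectors are
\begin{gather*}
\tfrac32\gamma z_1,\ \gamma z_2,\ \gamma z_3;\qquad
\gamma z_1,\ \gamma z_2,\ \gamma z_3;\qquad
(1-4\gamma)z_1,\ (1-4\gamma)z_2,\ (1-4\gamma)z_3;\\
\gamma z_1,\ \gamma z_2,\ \gamma z_3;\qquad
\tfrac12\gamma z_1,\ \gamma z_2,\ \gamma z_3 .
\end{gather*}
It ends at $z$. The first twelve edges end at height at least $\gamma h_1/2$.
The next two end at the heights $\gamma h_1$ and $\gamma(h_1+h_2)$. So the line
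lies in $H_s$ except for its endpoints.

Put $\Sigma_1:=\Sigma'$ and $\Sigma_{15}:=\Sigma'''$. Put
$\Sigma_7:=\sqrt\Phi\,\Sigma_*$, where $\Sigma_*$ is a fixed section of the
given type with unit flux. Carry $\Sigma_7$ to the edges $8$ and $9$ through
two fixed joints. By Lemma \ref{six}, the six joints between the edges $1$ and
$7$ can be chosen to carry $\Sigma_1$ to $\Sigma_7$. In the same way, the six
joints between the edges $9$ and $15$ can be chosen to carry $\Sigma_9$ to
$\Sigma_{15}$.

None of these choices depends on $\gamma$. The edges $7,8,9$ contribute at most
$C\sqrt\Phi$ to \eqref{cheap}, with $C$ independent of the end sections and of
$\Phi$. The other edges have length $O(\gamma)$, so their contribution is at
most $\sqrt\Phi$ if $\gamma$ is small enough.
\end{proof}

\begin{proposition}\label{laws}
Let $a<c$ belong to $I$.
\begin{itemize}
\item[(a)] If $\nu_1,\nu_2$ are linearly independent and orthogonal to
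$A(c)-A(a)$, then
\[
\bar g(a,c,\nu_1+\nu_2)\leq\bar g(a,c,\nu_1)+\bar g(a,c,\nu_2).
\]
\item[(b)] If $(a,c,\nu)$ is a jump, $a<b<c$ and $P_\nu(b)=0$, then
\[
\bar g(a,c,\nu)\leq\bar g(a,b,\nu)+\bar g(b,c,\nu).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Both circuits below consist of one arc with background $a$ and one arc with
background $c$, made of excursions and flat edges. By Lemma \ref{curve}(a), the
function $x\mapsto\xi_s\cdot x$ increases strictly along the arc with
background $s$. So each arc is simple. The two arcs can meet only on $\Pi$.

Suppose that the flat edges have been given sections of a common type and flux
$\Phi$. The circuit is then completed as follows.
\begin{itemize}
\item At an endpoint of a flat edge, the vectors $d_j$ and $d_{j+1}$ are
independent, since only one of them lies in $\Pi$. We take any joint and carry
the section to the adjacent edge.
\item Where an $a$-excursion and a $c$-excursion meet, the two adjacent edges
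have the same state, $v_+$ or $v_-$. By \eqref{same}, $\Pi$ is a joint there.
We take any section of the given type and flux on one of these edges and carry
it to the other.
\item Every excursion now has prescribed end sections, and Lemma
\ref{excursion} supplies the rest.
\end{itemize}

(a) We may assume that $\nu:=\nu_1+\nu_2$ is a unit vector. There is a triangle
$\Sigma\subset d^\perp$ whose inner normals, multiplied by the lengths of the
sides, are $-\nu,\nu_1,\nu_2$. Place it so that the first side lies in $\Pi$
and has an endpoint at the origin. Then $\Sigma\subset\bar H_a$.

Choose $f\in\Pi$, not parallel to $d$, so small that $d\pm f\in C_a$ and
$-d\pm f\in C_c$. For $L>0$ consider the circuit through the points
\[
0,\quad d+f,\quad(L+1)d+f,\quad(L+2)d,\quad(L+1)d-f,\quad d-f,\quad0 .
\]
Its six pieces are, in this order:
\begin{itemize}
\item an $a$-excursion; a flat edge with background $a$, state $c$ and section
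$\Sigma$; an $a$-excursion;
\item a $c$-excursion; a flat edge with background $c$, state $a$ and section
$-\Sigma$; a $c$-excursion.
\end{itemize}
The flat edges lie on the distinct lines $\pm f+\R d$, so the two arcs meet
only at their endpoints. The two sections have the same flux.

For both flat edges, $\ell_j=1$ and the side in $\Pi$ separates equal states.
The other two sides have lengths $|\nu_i|$ and carry the jumps
$(a,c,\nu_i/|\nu_i|)$. The displacements of the excursions and the flux do not
depend on $L$. Lemma \ref{tube} and \eqref{cheap} therefore give
\[
2L|d|\,\bar g(a,c,\nu)\leq2L|d|\big(\bar g(a,c,\nu_1)+\bar g(a,c,\nu_2)\big)+C,
\]
with $C$ independent of $L$. Let $L\to\infty$.

(b) The vector $A(b)-A(a)$ lies in $\Pi$. Let $f$ be a positive multiple of it,
so small that $-2d-f\in C_c$. Consider the circuit through the points
\[
0,\quad d,\quad d+f,\quad2d+f,\quad0 .
\]
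Its pieces are an $a$-excursion, a flat edge with background $a$ and state $b$,
another $a$-excursion, and a $c$-excursion. The last one meets $\Pi$ only at
its endpoints, so the polygon is simple.

As the section of the flat edge take a rectangle in $\bar H_a$, with a side of
length $1$ in $\Pi$ and with height $\gamma$. Its two sides of length $1$ carry
the jumps $(a,b,\nu)$ and $(b,c,\nu)$. Its flux is $\gamma|A(b)-A(a)|$. Lemma
\ref{tube} and \eqref{cheap} give
\[
|f|\,\bar g(a,c,\nu)\leq|f|\big(\bar g(a,b,\nu)+\bar g(b,c,\nu)
+2\gamma\|g\|_\infty\big)+C\sqrt\gamma ,
\]
with $C$ independent of $\gamma$. Let $\gamma\to0$.
\end{proof}

\section{Further estimates for the cell formula}

\begin{lemma}\label{cubic}
There is a constant $C_1$ with the following property. Let $0<\delta<1/4$, let
$(a,c,\nu)$ be a jump with $a<c$, and put
\[
b_1:=a+\delta(c-a),\qquad b_2:=c-\delta(c-a).
\]
If $P_\nu$ has no zero in $[b_1,b_2]$, then $\nu=\nu_1+\nu_2$, where
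$\nu_1,\nu_2$ are linearly independent and orthogonal to $A(c)-A(a)$,
$P_{\nu_i}(b_i)=0$, and
\[
(1-C_1\delta^3)\big(m(a,c,\nu_1)+m(a,c,\nu_2)\big)\leq m(a,c,\nu).
\]
\end{lemma}

\begin{proof}
The statement is unchanged if all normals change sign, so we may assume that
$P_\nu>0$ on $[b_1,b_2]$. By \eqref{vander}, the plane through
$A(a),A(b_i),A(c)$ has a normal $n_i$ such that
\begin{align*}
P_{n_1}(v)&=\omega_1(v)\,(v-a)(v-b_1)(c-v),\\
P_{n_2}(v)&=\omega_2(v)\,(v-a)(b_2-v)(c-v),
\end{align*}
where $\min|D|\leq\omega_i\leq\max|D|$. The vectors $n_1,n_2$ form a basis of
the plane orthogonal to $A(c)-A(a)$. Write $\nu=\alpha_1n_1+\alpha_2n_2$ and
put $\nu_i:=\alpha_in_i$. Evaluating $P_\nu$ at $b_2$ and at $b_1$ shows that
$\alpha_1>0$ and $\alpha_2>0$.

Within $(a,c)$, the function $P_{n_1}$ is negative only on $(a,b_1)$, and
\[
\int_a^{b_1}|P_{n_1}|\,dv\leq C\delta^3(c-a)^4,\qquad
\int_a^c|P_{n_1}|\,dv\geq\frac{(c-a)^4}C .
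\]
Here $C$ depends only on the bounds for $|D|$. The same estimates hold for
$P_{n_2}$, with $(b_2,c)$ in place of $(a,b_1)$. Hence
\[
m(a,c,\nu_i)\leq\int_a^cP_{\nu_i}\,dv+C_1\delta^3\,m(a,c,\nu_i).
\]
Add these two inequalities and use $\int_a^cP_\nu\,dv\leq m(a,c,\nu)$.
\end{proof}

The next result says that a penalty on large jumps, however heavy, disappears
after relaxation.

\begin{proposition}\label{penalty}
Let $K,\theta>0$, and for unit normals let
\[
g(a,c,\nu):=m(a,c,\nu)+K\,\mathbf 1_{\{|c-a|>\theta\}} .
\]
Then $\bar g\leq m$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1/4)$ with $C_1\delta^3<1$. We claim that, for every $n\geq0$,
\begin{equation}\label{induct}
\bar g(a,c,\nu)\leq(1-C_1\delta^3)^{-n}\,m(a,c,\nu)
\qquad\text{if }|c-a|\leq\theta(1-\delta)^{-n}.
\end{equation}
For $n=0$ this follows from $\bar g\leq g$. Assume it for $n$, and let
$0<c-a\leq\theta(1-\delta)^{-n-1}$.

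Suppose first that $P_\nu(b)=0$ for some $b\in[b_1,b_2]$. Then $b-a$ and $c-b$
are at most $\theta(1-\delta)^{-n}$, and
$m(a,c,\nu)=m(a,b,\nu)+m(b,c,\nu)$. By Proposition \ref{laws}(b) and the
induction hypothesis,
\begin{equation}\label{split}
\bar g(a,c,\nu)\leq(1-C_1\delta^3)^{-n}\,m(a,c,\nu).
\end{equation}
Otherwise, take $\nu_1,\nu_2$ from Lemma \ref{cubic}. By homogeneity,
\eqref{split} applies to each of them. Proposition \ref{laws}(a) and Lemma
\ref{cubic} then give \eqref{induct} for $n+1$.

Now let $n$ be the least integer with $n\geq\delta^{-1}|\log(|I|/\theta)|$.
Then \eqref{induct} covers all jumps with states in $I$. Since $n\delta^3\to0$
as $\delta\to0$, we conclude that $\bar g\leq m$.
\end{proof}

\begin{proposition}\label{step}
Let $u$ be a polyhedral solution, $\O$ a ball and $\tau,r>0$. There is a
polyhedral solution $\tilde u$ such that
\begin{itemize}
\item[(a)] $\tilde u=u$ outside a compact subset of $\O$, and
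$\LL^3(\{\tilde u\neq u\})\leq\tau$;
\item[(b)] $M(\tilde u,\O)\leq M(u,\O)+\tau$;
\item[(c)] the facets of $\tilde u$ with $|\tilde u^+-\tilde u^-|>\tau$ have
total area at most $\tau$ in $\O$;
\item[(d)] for every ball $B_\rho(x)$,
\[
\esssup_{B_\rho(x)}\tilde u\leq\esssup_{B_{\rho+r}(x)}u+\tau,\qquad
\essinf_{B_\rho(x)}\tilde u\geq\essinf_{B_{\rho+r}(x)}u-\tau .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Take $g$ as in Proposition \ref{penalty}, with $\theta:=\tau$ and
$K:=(M(u,\O)+\tau)/\tau$. For each jump $(a,c,\nu)$ of $u$, $a<c$, apply that
proposition with $I$ replaced by $I\cap(a-\tau,c+\tau)$; this interval also
satisfies \eqref{H}. We obtain competitors with values in this interval, whose
cell energies exceed $m(a,c,\nu)$ by as little as we wish.

Lemma \ref{insert} now gives $\tilde u$ with $G(\tilde u,\O)\leq M(u,\O)+\tau$.
This inequality implies (b) and (c). Properties (a) and (d) follow from the
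description of $\tilde u$ in that lemma.
\end{proof}

\section{Solutions without jumps}

\begin{proof}[Proof of Theorems \ref{precise} and \ref{gamma}]
We construct polyhedral solutions $u_k$ with values in $I$, starting from
$u_0$, together with positive numbers $\tau_k$ and $r_k$. Put $\tau_0:=\tau/2$,
$r_0:=1$ and $M_k:=M(u_k,\O)$. Suppose that $u_k$, $\tau_k$ and $r_k$ have been
chosen.

First pick $\zeta_k\in C_c^\infty(\O\times\R)$ with $|\zeta_k|\leq1$ and
$\langle\sigma_{u_k},\zeta_k\rangle\geq M_k-\tau_k$. Choose
$\tau_{k+1}\leq\tau_k/2$ so small that, for every solution $w$ with values in
$\bar I$,
\begin{equation}\label{stable}
\LL^3(\{w\neq u_k\})\leq2\tau_{k+1}\quad\Longrightarrow\quad
\langle\sigma_w,\zeta_k\rangle\geq M_k-2\tau_k .
\end{equation}
Let $u_{k+1}$ be given by Proposition \ref{step}, applied to $u_k$ with the
parameters $\tau_{k+1}$ and $r_k$.

To choose $r_{k+1}$, consider the points of $\bar\O$ at which the oscillation
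of $u_{k+1}$ exceeds $\tau_{k+1}$. Such a point lies on a facet counted in
Proposition \ref{step}(c), or on the intersection of two defining planes, or on
the intersection of such a plane with $\partial\O$. So these points form a set
of $\HH^2$ measure at most $\tau_{k+1}$. Cover it by open balls such that the
sum of the squares of their diameters is at most $C\tau_{k+1}$, with $C$ an
absolute constant. Let $O_{k+1}$ be the union of these balls.

Every point of the compact set $\bar\O\setminus O_{k+1}$ has a neighbourhood on
which the oscillation of $u_{k+1}$ is at most $\tau_{k+1}$. Hence there is
$r_{k+1}\leq r_k/2$ such that
\begin{equation}\label{smallosc}
\osc\big(u_{k+1},B_{3r_{k+1}}(x)\big)\leq\tau_{k+1}
\qquad\text{for all }x\in\bar\O\setminus O_{k+1}.
\end{equation}
This completes the induction.

\emph{Convergence.} Since $\LL^3(\{u_{k+1}\neq u_k\})\leq\tau_{k+1}$, the
sequence converges almost everywhere to a weak solution $u$, and
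\[
\LL^3(\{u\neq u_k\})\leq2\tau_{k+1}.
\]
This gives (i). We have $M_k\leq M_0+\tau_0$, and $u_k=u_0$ outside a compact
subset of $\O$. So the measures $\sigma_{u_k}$ are locally bounded in
$\R^3\times\R$, and they converge weakly$^*$ to $\sigma_u$. Thus $u$ has finite
entropy production.

\emph{Total mass.} Lower semicontinuity and \eqref{stable} give, for every $k$,
\[
M_k-2\tau_k\leq|\sigma_u|(\O\times\R)\leq\liminf_{j\to\infty}M_j\leq M_0+\tau_0 .
\]
The case $k=0$ is the first assertion of (iv). Letting $k\to\infty$ we get
\begin{equation}\label{strict}
M_k\to|\sigma_u|(\O\times\R).
\end{equation}
By \eqref{strict} no mass escapes to $\partial\O$. So the integrals of bounded
continuous functions over $\O\times\R$ with respect to $\sigma_{u_k}$ converge,
and by \eqref{production}, $\mu_\eta(u_k)(\O)\to\mu_\eta(u)(\O)$. On the other
hand $\mu_\eta(u_k)(\O)=\mu_\eta(u_0)(\O)$, because $u_k=u_0$ near
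$\partial\O$. This proves (iii).

If $\sigma_{u_0}\geq0$, then (iii) with $\eta(v)=v^2/2$ gives
$\sigma_u(\O\times\R)=M_0$. Hence
$2\sigma_u^-(\O\times\R)=|\sigma_u|(\O\times\R)-M_0\leq\tau$, which completes
(iv).

\emph{Continuity.} Let $k\geq1$ and $x\in\O\setminus O_k$. Apply Proposition
\ref{step}(d) at all steps after the $k$-th. Since
$\sum_{j\geq k}r_j\leq2r_k$ and $\sum_{j>k}\tau_j\leq\tau_k$, we obtain from
\eqref{smallosc}
\[
\osc\big(u,B_{r_k}(x)\big)\leq\osc\big(u_k,B_{3r_k}(x)\big)+2\tau_k\leq3\tau_k .
\]
So $u$ is continuous at every point of $\O$ which lies outside infinitely many
of the sets $O_k$. The remaining points belong to
$\bigcup_n\bigcap_{k\geq n}O_k$. Each of these intersections is $\HH^2$-null,
by the choice of the coverings. This proves (ii).

\emph{The $\Gamma$-limit.} The upper $\Gamma$-limit is lower semicontinuous in
$L^1$. By Proposition \ref{upper} and \eqref{strict},
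\[
(\Gamma\text{-}\limsup I_\e)\big(A(u),u\big)\leq\lim_{k\to\infty}2M_k
=2|\sigma_u|(\O\times\R).
\]
Proposition \ref{lower} gives the opposite inequality for the lower
$\Gamma$-limit. If $u_0$ has a facet meeting $\O$, then $M_0>0$, because
$P_\nu$ has at most three zeros. By (iv) the $\Gamma$-limit is then positive
for $\tau<M_0$. By (ii), $\HH^2(J_u\cap\O)=0$.
\end{proof}

\begin{lemma}\label{diffuse}
Let $Y$ be a bounded vector field on an open set $U\subset\R^N$, continuous at
$\HH^{N-1}$-a.e.\ point. Suppose that $\mu:=\Div Y$ is a locally finite
measure. Then $|\mu|(E)=0$ for every Borel set $E\subset U$ of $\sigma$-finite
$\HH^{N-1}$ measure.
\end{lemma}

\begin{proof}
The divergence theorem, applied to $Y$ minus a constant, gives
\[
|\mu(B_r(x))|\leq Cr^{N-1}\osc(Y,B_r(x))
\]
for almost every small $r$. By monotone approximation of the open ball this
holds for every small $r$. By the Besicovitch differentiation theorem,
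$|\mu(B_r(x))|/|\mu|(B_r(x))\to1$ at $|\mu|$-a.e.\ $x$. So the upper
$(N-1)$-dimensional density of $|\mu|$ is bounded $|\mu|$-a.e., and it vanishes
at $|\mu|$-a.e.\ point of continuity of $Y$.

Now use Theorem \ref{density}. The first fact shows that the set of
discontinuity points is $|\mu|$-null. The second then shows that $|\mu|$
vanishes on sets of finite $\HH^{N-1}$ measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that $A',A'',A'''$ are linearly independent at some point. Suppose
not. Then there is an interval on which $A'=0$, or $A''$ is a continuous
multiple of $A'$, or $A'''$ is a combination of $A'$ and $A''$ with continuous
coefficients. By uniqueness for linear differential equations, $A'$ stays in a
fixed subspace of dimension at most two on this interval. Since $N\geq3$, this
contradicts genuine nonlinearity.

After a permutation of the coordinates, the flux $\hat A:=(A_1,A_2,A_3)$
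therefore satisfies \eqref{H} on a small interval $I$. Take $a<c<b$ in $I$, and
let $\nu$ be a unit normal to the plane through $\hat A(a),\hat A(c),\hat A(b)$.
Then $P_\nu$ has no zero in $(a,c)$, and we choose the sign of $\nu$ so that
$P_\nu>0$ there. The elementary solution $u_0$ with jump $(a,c,\nu)$ satisfies
$\mu_\eta(u_0)(\O)<0$ whenever $\eta''>0$, where $\O$ is the unit ball of
$\R^3$.

Let $\hat u$ be the solution given by Theorem \ref{precise} for $\hat A$, $u_0$
and $\O$. Put
\[
u(x):=\hat u(x_1,x_2,x_3),\qquad U:=\O\times(0,1)^{N-3}.
\]
Then $u$ solves \eqref{law}, and $\sigma_u$ is the product of $\sigma_{\hat u}$
with Lebesgue measure in the remaining variables. The product of an
$\HH^2$-null set with $\R^{N-3}$ is $\HH^{N-1}$-null. So (i) and (ii) follow
from Theorem \ref{precise}(ii) and (iii). Finally, (iii) is Lemma \ref{diffuse}
with $Y=q(u)$.
\end{proof}

\appendix
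\section{Notation and quoted results}

\noindent$\bullet$ $\LL^N$ is Lebesgue measure and $\HH^k$ is $k$-dimensional
Hausdorff measure. For a signed measure $\sigma$, we write $|\sigma|$ for its
total variation and $\sigma^-$ for its negative part.

\noindent$\bullet$ $|\Gamma|$ is the length of a segment and $\per(\Sigma)$ is
the perimeter of a polygon. $A[s_0,\ldots,s_k]$ is the divided difference of
order $k$.

\noindent$\bullet$ $\osc(u,B)$ is the essential oscillation of $u$ on $B$. The
oscillation of $u$ at $x$ is the limit of $\osc(u,B_r(x))$ as $r\to0$. We say
that $u$ is \emph{continuous at $x$} if this limit is zero. When this holds
almost everywhere, $x\mapsto\lim_{r\to0}\esssup_{B_r(x)}u$ is a representative
of a scalar function $u$ which is continuous, in the usual sense, at all such
points.

\noindent$\bullet$ $J_u$ is the approximate jump set of $u$, with traces
$u^\pm$ and normal $\nu_u$ pointing to the side of $u^+$; see \cite{AFP}. A
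point of continuity does not belong to $J_u$.

\begin{theorem}[{\cite[Theorem 2.56]{AFP}}]\label{density}
Let $\mu$ be a positive Radon measure, $E$ a Borel set and $t>0$. If
$\limsup_{r\to0}r^{-k}\mu(B_r(x))\leq t$ for all $x\in E$, then
$\mu(E)\leq C_k\,t\,\HH^k(E)$, where $C_k$ depends only on $k$.
\end{theorem}

The following is the case of the upper bound of \cite{P1} that we use. The
general statement is reproduced in \cite[Theorem 1.1]{P2}.

\begin{theorem}[Poliakovsky]\label{polupper}
Let $F\geq0$ be of class $C^1$ and let $\O\subset\R^N$ be open. Let
$\phi=(h,\psi)$ belong to $BV\cap L^\infty$ on $\R^N$, with $\Div h=0$,
$|D\phi|(\partial\O)=0$ and $F(0,\phi)=0$ a.e.\ in $\O$. Then there are smooth
$\phi_\e=(h_\e,\psi_\e)$ with $\Div h_\e=0$, converging to $\phi$ in $L^1$,
such that
\[
\lim_{\e\to0^+}\int_\O\frac1\e F(\e\nabla\phi_\e,\phi_\e)\,dx
=K_{per}(\phi)\leq K_1(\phi)=\int_{J_\phi\cap\O}E_1\,d\HH^{N-1}.
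\]
Here $E_1$ is the infimum of $\int_\R F(\zeta'\otimes\nu_\phi,\zeta)\,ds$ over
the $C^1$ profiles $\zeta$ which equal $\phi^\pm$ near $\pm\infty$ and whose
$h$-component has constant scalar product with $\nu_\phi$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{AB} L. Ambrosio and A. Braides, \emph{Functionals defined on
partitions in sets of finite perimeter II: semicontinuity, relaxation and
homogenization}, J. Math. Pures Appl. 69 (1990).

\bibitem{ADM} L. Ambrosio, C. De Lellis and C. Mantegazza, \emph{Line energies
for gradient vector fields in the plane}, Calc. Var. Partial Differential
Equations 9 (1999).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded
Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BBMN} G. Bellettini, L. Bertini, M. Mariani and M. Novaga,
\emph{$\Gamma$-entropy cost for scalar conservation laws}, Arch. Ration. Mech.
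Anal. 195 (2010).

\bibitem{BBM} S. Bianchini, P. Bonicatto and E. Marconi, \emph{A Lagrangian
approach to multidimensional scalar conservation laws}, SISSA preprint, 2017.

\bibitem{BM} S. Bianchini and E. Marconi, \emph{On the structure of
$L^\infty$-entropy solutions to scalar conservation laws in one-space
dimension}, Arch. Ration. Mech. Anal. 226 (2017).

\bibitem{COW} G. Crippa, F. Otto and M. Westdickenberg, \emph{Regularizing
effect of nonlinearity in multidimensional scalar conservation laws}, Lect.
Notes Unione Mat. Ital. 5, Springer, 2008.

\bibitem{Daf} C. M. Dafermos, \emph{Continuous solutions for balance laws},
Ric. Mat. 55 (2006).

\bibitem{DO} C. De Lellis and F. Otto, \emph{Structure of entropy solutions to
the eikonal equation}, J. Eur. Math. Soc. 5 (2003).

\bibitem{DOW} C. De Lellis, F. Otto and M. Westdickenberg, \emph{Structure of
entropy solutions for multi-dimensional scalar conservation laws}, Arch.
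Ration. Mech. Anal. 170 (2003).

\bibitem{DR} C. De Lellis and T. Rivi\`ere, \emph{The rectifiability of entropy
measures in one space dimension}, J. Math. Pures Appl. 82 (2003).

\bibitem{LLP} X. Lamy, A. Lorent and G. Peng, \emph{On Aviles-Giga limit states
with $L^p$ entropy productions}, arXiv:2604.01439.

\bibitem{LM} X. Lamy and E. Marconi, \emph{Rectifiability of entropy
productions for weak solutions of the 2D eikonal equation with supercritical
regularity}, arXiv:2509.16692.

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, \emph{A kinetic
formulation of multidimensional scalar conservation laws and related
equations}, J. Amer. Math. Soc. 7 (1994).

\bibitem{M1} E. Marconi, \emph{The rectifiability of the entropy defect measure
for Burgers equation}, J. Funct. Anal. 283 (2022).

\bibitem{M2} E. Marconi, \emph{Rectifiability of entropy defect measures in a
micromagnetics model}, Adv. Calc. Var. 16 (2023).

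\bibitem{M3} E. Marconi, \emph{On the structure of weak solutions to scalar
conservation laws with finite entropy production}, Calc. Var. Partial
Differential Equations 61 (2022).

\bibitem{P1} A. Poliakovsky, \emph{On the $\Gamma$-limit of singular
perturbation problems with optimal profiles which are not one-dimensional.
Part I: The upper bound}, arXiv:1112.2305.

\bibitem{P2} A. Poliakovsky, \emph{On the $\Gamma$-limit of singular
perturbation problems with optimal profiles which are not one-dimensional.
Part II: The lower bound}, arXiv:1112.2968.

\bibitem{RS} T. Rivi\`ere and S. Serfaty, \emph{Compactness, kinetic
formulation, and entropies for a problem related to micromagnetics}, Comm.
Partial Differential Equations 28 (2003).

\bibitem{Sil} L. Silvestre, \emph{Oscillation properties of scalar conservation
laws}, Comm. Pure Appl. Math. 72 (2019).

\end{thebibliography}

\end{document}
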